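\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\begin{center}
\textbf{\large An ideal of height $d$ with few generators has almost $d^2$ relations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Bruns [3] showed that the tail of any finite free resolution can be continued to a resolution
$$\cdots \longrightarrow R^7\longrightarrow R^5\longrightarrow R^3\longrightarrow R$$
of a cyclic module. He conjectured that the syzygies occurring there have the least possible ranks. This became the syzygy theorem of Evans and Griffith [10], which by Andr\'e's work [1] also holds in mixed characteristic.

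The ideals of Bruns have height at most three. For ideals of large height, far more is expected. Let $R$ be a local ring, $I$ an ideal of height $d$, and $\beta_i$ the $i$-th Betti number of $R/I$. When $R/I$ has finite projective dimension, Buchsbaum and Eisenbud [6] and Horrocks [11, Problem 24] predict
$$\beta_i\ \geq\ \binom{d}{i}.$$
For $i=1$ this is Krull's height theorem. For $i=2$ it is open, even over polynomial rings. It is known for special classes, among them monomial ideals, licci ideals [12] and graded ideals of small regularity [9]. The consequence $\sum\beta_i\geq 2^d$ has been proved in wide generality by Walker [17] and by VandeBogert and Walker [16], but it gives no information on $\beta_i$ for fixed $i$. To our knowledge, all published bounds for a fixed $\beta_i$ that apply to every ideal are linear in $d$; see the survey [2].

We prove the following statements. They hold over every Noetherian local ring, with no hypothesis on projective dimension, grading or characteristic. The terms $o(1)$ refer to $d\to\infty$.

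\begin{enumerate}
\item[(A)] If $\beta_1\leq d^{1+o(1)}$, then $\beta_2\geq d^{2-o(1)}$. The exponent $2$ is the conjectured one, and complete intersections show that it is optimal.
\item[(B)] Every ideal of height $d$ has $\beta_2\geq d^{16/15-o(1)}$.
\item[(C)] Fix $k\geq2$. If $\beta_i\leq d^{i+o(1)}$ for all $i<k$, then $\beta_j\geq d^{j-o(1)}$ for some $j$ with $k\leq j\leq 2k-2$.
\end{enumerate}

Statement (C) is Theorem 3. It says that the Betti numbers cannot fall short of the conjectured exponents throughout the interval $[k,2k-2]$ unless they have exceeded them earlier. Statements (A) and (B) are the two ends of an explicit inequality between the numbers of generators and relations (Theorem 4 and its corollary). We do not prove the conjecture itself. Our bounds are asymptotic, and (A) and (C) require upper bounds on the earlier Betti numbers.

Buchsbaum and Eisenbud hoped to derive their inequalities from an associative multiplication on the minimal resolution, which in general does not exist. We use only products of two elements of low degree. From these we build a complex that receives the Koszul complex of $I$ and whose ranks are all bounded in terms of the first few Betti numbers (Theorem 2). If those Betti numbers are too small, the ranks of this complex grow more slowly than binomial coefficients. An integral inequality (Theorem 1) shows that such slow growth forces $I$ to have many generators.

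The proof of Theorem 1 uses ideas from several sources. Testing a free complex against line bundles on a product of projective lines is due to Eisenbud and Schreyer [8], and was extended by Eisenbud and Erman [7]. Iyengar, Ma and Walker [13] used the Frobenius map to carry such arguments to singular rings. The exact Koszul complex on a blow-up is familiar from proofs of the Brian\c{c}on--Skoda theorem, cf.\ [14]. The regularity estimate in the proof of Theorem 2 is modelled on the bounds for Koszul cycles of Bruns, Conca and R\"omer [4].

Throughout, $R$ is a commutative Noetherian local ring with maximal ideal $\mf m$ and residue field $\Bbbk$, and $I\subset\mf m$ is an ideal. We write $F$ for the minimal free resolution of $R/I$, so that $\beta_i=\rank F_i$. Length is denoted by $\ell$, and the Koszul complex on a sequence $f$ by $K(f)$.

By an \emph{$I$-complex} we mean a complex
$$C:\quad\cdots\longrightarrow C_2\longrightarrow C_1\stackrel{\partial}{\longrightarrow} C_0=R$$
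of finitely generated free modules with the following two properties:
\begin{enumerate}
\item $\partial C_1\subset I$;
\item for some generating sequence $f$ of $I$ there is a chain map $K(f)\to C$ that is the identity in degree $0$.
\end{enumerate}
Such a map then exists from $K(y)$ for every finite sequence $y$ in $I$, because $K(y)$ maps to $K(f)$. No exactness is required. If $R\to R'$ is a local homomorphism, then $C\otimes R'$ is an $IR'$-complex.

\section{On the ranks in an $I$-complex}

The theorem of this section bounds a weighted sum of the ranks of an $I$-complex from below. The weights depend on a polynomial with real roots, which we are free to choose.

\begin{thm}
Let $R$ have prime characteristic $p$ and dimension $n\geq2$. Let $I$ be $\mf m$-primary and let $C$ be an $I$-complex. Let $J$ be an integer with $1\leq J\leq n$, and let $0<z_1<\dots<z_{n-1}$ be real numbers with $z_i\geq i+1$ for all $i\geq J$. Put $z_0=-\infty$, $z_n=\infty$ and
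$$P(u)=\prod_{i=1}^{n-1}\Bigl(1-\frac{u}{z_i}\Bigr).$$
Then for every $\lambda$ with $0<\lambda<1$,
$$1-\lambda\ \leq\ \sum_{j=1}^{J}\ \rank C_j\int_{[\lambda,J]\cap[z_{j-1},z_j]}|P(u)|\,du .$$
\end{thm}

We need a standard estimate, in a form that is uniform in the twist. For $b\in\mathbb Z^r$ put $\|b\|=1+\sum|b_l|$.

\begin{lem}
Let $Y=(\PP^1)^r$ over an infinite field, $r\geq1$, and let $\mc G$ be a coherent sheaf of rank $\nu$ on $Y$. Then for all $i$ and all $b\in\mathbb Z^r$,
$$h^i(\mc G(b))=\nu\,h^i(\mc O_Y(b))+O(\|b\|^{r-1}).$$
\end{lem}

\begin{proof}
We first show that $h^i(\mc G(b))=O(\|b\|^s)$ if the support of $\mc G$ has dimension at most $s$. This is clear for $s=0$. For $s>0$ choose a fibre $D_l$ of the $l$-th projection that contains no associated point of $\mc G$. The sequence
$$0\longrightarrow\mc G(-D_l)\longrightarrow\mc G\longrightarrow\mc G|_{D_l}\longrightarrow0$$
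and induction on $s$ show that changing $b_l$ by $1$ changes $h^i(\mc G(b))$ by $O(\|b\|^{s-1})$. Fewer than $\|b\|$ such steps lead from $0$ to $b$, which proves the claim.

For $c\gg0$ the sheaf $\mc O_Y(-c,\dots,-c)^\nu$ embeds in both $\mc G$ and $\mc O_Y^\nu$. Both cokernels have support of dimension less than $r$, and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem 1.} After passing to $R[T]_{\mf mR[T]}$ we may assume that $\Bbbk$ is infinite. Then $I$ has a reduction $\mf y=(y_1,\dots,y_n)$ generated by a system of parameters. Hence there is an integer $c\geq0$ with $I^q\subset\mf y^{q-c}$ for all $q\geq c$.

Let $q$ be a large power of $p$, and let $C'$ be the base change of $C$ along the $q$-th power map of $R$. Thus $C'$ arises by raising all matrix entries to the $q$-th power. It has the same ranks as $C$, it satisfies $\partial C'_1\subset\mf y^{q-c}$, and there is a chain map
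$$K':=K(y_1^q,\dots,y_n^q)\longrightarrow C'$$
that is the identity in degree $0$. All $O$-terms below refer to $q\to\infty$, the other data being fixed.

\medskip
\emph{The test sheaves.} Let $Y=(\PP^1)^{n-1}$. Multiplication of binary linear forms gives a finite flat surjection $Y\to\PP^{n-1}$, under which $\mc O(1)$ pulls back to $\mc O(1,\dots,1)$. The blow-up of $\mf y$ is a closed subscheme of $\PP^{n-1}_R$. Let $X\subset Y_R$ be its inverse image. By flatness $\mc I=\mf y\mc O_X$ is an invertible ideal, isomorphic to $\mc O_X(1,\dots,1)$. The divisor $E$ defined by $\mc I$ is a closed subscheme of $Y_{R/\mf y}$ of dimension $n-1$. Choose a coefficient field of the Artinian ring $R/\mf y$. Then $\mc O_E$ becomes a coherent sheaf on $Y_\Bbbk$ of some rank $\nu>0$.

Put $\mc L=\mc O_X(\lceil z_1q\rceil,\dots,\lceil z_{n-1}q\rceil)$ and $\mc L_t=\mc L\otimes\mc I^t$ for $t\in\mathbb Z$. The $\mc L_t$ form a descending chain, and $\mf y\mc L_t=\mc L_{t+1}$. For $t\leq t'$ let
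$$Q[t,t')=\mc L_t/\mc L_{t'} .$$
By the K\"unneth formula, $h^i(\mc O_Y(b))$ equals $\prod|b_l+1|$ if exactly $i$ of the $b_l$ are negative, and is zero otherwise. Let $\Theta=\nu z_1\cdots z_{n-1}$. For $t=O(q)$ and $u=-t/q$, the lemma therefore gives
$$\ell\,H^i(Q[t,t+1))=O(q^{n-2})+
\begin{cases}\Theta q^{n-1}|P(u)| & \text{if } z_i\leq u\leq z_{i+1},\\ 0&\text{otherwise.}\end{cases}$$
Summing over the layers, we obtain for $t\leq t'$ of size $O(q)$
\begin{equation}
\ell\,H^i(Q[t,t'))\ \leq\ \Theta q^n\int_{[-t'/q,\,-t/q]\cap[z_i,z_{i+1}]}|P(u)|\,du\ +\ O(q^{n-1}).
\end{equation}
A layer with $0\leq t=O(q)$ has $\ell H^1=O(q^{n-2})$, and $P(u)\geq1$ for $u\leq0$. So the long exact sequences also give, for $0\leq t'=O(q)$,
\begin{equation}
\ell\,H^0(Q[0,t'))\ \geq\ \Theta q^{n-1}t'-O(q^{n-1}).
\end{equation}

For a bounded chain complex $\mc D$ of sheaves on $X$ we write $\HH_i(\mc D)=H^{-i}\mathbf R\Gamma(X,\mc D)$. Filtering $\mc D$ by its terms gives
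\begin{equation}
\ell\,\HH_i(\mc D)\ \leq\ \sum_j\ell\,H^{j-i}(\mc D_j).
\end{equation}
We write $\mc D_{\leq J}$ for the subcomplex of terms of degree at most $J$, and $\mc D_{>J}$ for the quotient by it.

Now put $s=\lfloor\lambda q\rfloor$, $w=q-c-s$ and $w'=w+nq$. The inclusion $R=C'_0\to C'_{\leq J}$ and the inclusions among the $\mc L_t$ induce maps
$$H^0(Q[0,w'))\ \stackrel{\varphi}{\longrightarrow}\ \HH_0\bigl(C'_{\leq J}\otimes Q[-s,w)\bigr)\ \stackrel{\psi}{\longrightarrow}\ \HH_0\bigl(C'_{\leq J}\otimes Q[-Jq,w)\bigr).$$
We shall see that $\varphi$ has a large image and $\psi\varphi$ a small one. Thus $\psi$ has a large kernel, and this forces $C$ to be large.

\medskip
\emph{The image of $\varphi$.} Since $s+w=q-c$, the ideal $\partial C'_1$ annihilates $Q[-s,w)$. Hence this sheaf, placed in degree $0$, is a direct summand of the complex $C'_{\leq J}\otimes Q[-s,w)$. The corresponding component of $\varphi$ is
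$$H^0(Q[0,w'))\longrightarrow H^0(Q[0,w))\hookrightarrow H^0(Q[-s,w)).$$
The cokernel of the first map embeds in $H^1(Q[w,w'))$, which has length $O(q^{n-1})$ by (1). By (2),
\begin{equation}
\ell(\operatorname{Im}\varphi)\ \geq\ (1-\lambda)\Theta q^n-O(q^{n-1}).
\end{equation}

\emph{The image of $\psi\varphi$.} The sections $y_1^q,\dots,y_n^q$ generate the line bundle $\mc I^q$. Their Koszul complex $\mc K$, with terms $\mc K_j=K'_j\otimes\mc I^{-jq}$, is therefore locally split exact. So $\mc D=\mc K\otimes Q[0,w')$ is an exact complex, with terms
$$\mc D_j=K'_j\otimes Q[-jq,\,w'-jq).$$
For $j\leq J$ we have $-jq\geq-Jq$ and $w'-jq\geq w$. The inclusions among the $\mc L_t$ thus give chain maps
$$\mc D_{\leq J}\longrightarrow K'_{\leq J}\otimes Q[-Jq,w)\longrightarrow C'_{\leq J}\otimes Q[-Jq,w).$$
It follows that $\psi\varphi$ factors through $\HH_0(\mc D_{\leq J})\cong\HH_1(\mc D_{>J})$. For $J<j\leq n$ we have $z_{j-1}\geq j$. So when (1) is applied to $H^{j-1}(\mc D_j)$, the domain of integration has measure zero. By (3),
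\begin{equation}
\ell(\operatorname{Im}\psi\varphi)=O(q^{n-1}).
\end{equation}

\emph{The kernel of $\psi$.} The exact sequence
$$0\longrightarrow Q[-s,w)\longrightarrow Q[-Jq,w)\longrightarrow Q[-Jq,-s)\longrightarrow0$$
shows that $\operatorname{Ker}\psi$ is a quotient of $\HH_1(C'_{\leq J}\otimes Q[-Jq,-s))$. By (3) and (1),
\begin{equation}
\ell(\operatorname{Ker}\psi)\ \leq\ \Theta q^n\sum_{j=1}^J\rank C_j\int_{[\lambda,J]\cap[z_{j-1},z_j]}|P(u)|\,du\ +\ O(q^{n-1}).
\end{equation}

Finally, $\ell(\operatorname{Im}\varphi)\leq\ell(\operatorname{Im}\psi\varphi)+\ell(\operatorname{Ker}\psi)$. Insert (4), (5) and (6), divide by $\Theta q^n$, and let $q\to\infty$. \qed

\begin{remark}
For $J=1$ and $z_i=i+1$ we have $P(1)=1/n$. Letting $\lambda\to1$ gives $\rank C_1\geq n$. Thus the simplest case of Theorem 1 recovers Krull's bound exactly.
\end{remark}

In the following corollary we choose the roots so that $z_j$ is roughly $j/\rho(\theta)$ when $j=n^\theta$. We also remove the hypothesis on the characteristic.

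\begin{cor}
Let $0<\theta_0<1$, and let $\rho:[0,1]\to[1,\infty)$ be continuous, nonincreasing, and equal to $1$ on $[\theta_0,1]$. Put $G(\theta)=\int_\theta^1\rho$. Let $c\geq0$ and $\eta>0$. Then the following holds for all $n$ that are sufficiently large in terms of these data.

Let $R$ be any local ring of dimension $n+1$, let $I$ be $\mf m$-primary, and let $C$ be an $I$-complex. Write $\theta_j=\log j/\log n$ for $j\geq1$, and suppose that
$$\rank C_{j+1}\ \leq\ n^{\,c+j\left(G(\theta_j)/\rho(\theta_j)-\eta\right)}\qquad\text{for }1\leq j<n^{\theta_0}.$$
Then $\rank C_1\geq n^{G(0)-\eta}$.
\end{cor}

\begin{proof}
We first pass to prime characteristic. We may discard the $C_j$ with $j>n+1$, and ask for the chain map from $K(f)$ only in degrees at most $n+1$, since the proof of Theorem 1 uses nothing beyond degree $n$. Factoring out a minimal prime of maximal dimension, we may assume that $R$ is a domain.

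If $R\supset\mathbb Q$, we apply Hochster's finiteness theorem [5, Theorem 8.4.1]. It concerns a finite system of polynomial equations over $\mathbb Z$ with a solution in a Noetherian local ring containing a field, in which specified unknowns $x_1,\dots,x_{n+1}$ form a system of parameters. It asserts that the system then has such a solution in a Noetherian local domain of prime characteristic. Our data form a system of this kind. The unknowns are a system of parameters $x$, generators $f$ of $I$, the entries of the differentials and of the chain map, and auxiliary coefficients. The equations say that $x_i\in(f)$, that $f_l^N\in(x)$ for a fixed $N$, that $\partial^2=0$, that $\partial C_1\subset(f)$, and that the chain map commutes with the differentials.

So we may assume that $R$ is a domain with residue characteristic $p>0$. Factor out $p$ if $p\neq0$ in $R$, and any nonzero element of $\mf m$ otherwise. The resulting ring has characteristic $p$ and dimension $n$, and Theorem 1 applies.

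Put $\rho_0=\rho(0)$ and $\kappa=(1-\theta_0)/\rho_0$, so that $G/\rho\geq\kappa$ on $[0,\theta_0]$. Let
$$h=\frac{c+2}{\kappa},\qquad z_j=\frac{j+h}{\rho(\theta_j)},\qquad J=\lceil n^{\theta_0}\rceil .$$
The $z_j$ increase strictly, and $z_j=j+h\geq j+1$ for $j\geq J$. For large $n$ we have $J\leq n-1$. Fix $\lambda\in(0,1)$ with $\lambda G(0)>G(0)-\eta$. Comparison with an integral gives
\begin{equation}
S_j:=\sum_{i=j}^{n-1}\frac1{z_i}\ \geq\ \int_j^n\frac{\rho(\log x/\log n)}{x+h}\,dx\ \geq\ G(\theta_j)\log n-\rho_0\log(1+h).
\end{equation}

Let $1\leq j\leq J-1$ and $z_j\leq u\leq z_{j+1}$. For $i\leq j$ we have
$$|1-u/z_i|\leq z_{j+1}/z_i\leq\rho_0(j+1)/i ,$$
and the product of these $j$ factors is at most $(2e\rho_0)^j$. For $i>j$ we have $0\leq1-u/z_i\leq\exp(-z_j/z_i)$. Together with (7), this yields
$$|P(u)|\ \leq\ (2e\rho_0)^j\exp(1-z_jS_j)\ \leq\ c_1^{\,j}\;n^{-(j+h)G(\theta_j)/\rho(\theta_j)},$$
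where $c_1$ depends only on $\rho_0$ and $h$. As soon as $n^\eta\geq c_1$, we obtain
$$\rank C_{j+1}\cdot|P(u)|\ \leq\ c_1^{\,j}\,n^{c-\eta j-h\kappa}\ \leq\ n^{-2}.$$
Thus $C_2,\dots,C_J$ together contribute at most $Jn^{-2}\leq1/n$ to the sum in Theorem 1.

For $\lambda\leq u\leq z_1$ we have $0\leq P(u)\leq\exp(-\lambda S_1)$, and $z_1\leq1+h$. Theorem 1 and (7) now give
$$1-\lambda-\frac1n\ \leq\ \rank C_1\cdot(1+h)^{1+\rho_0}\,n^{-\lambda G(0)} .$$
The assertion follows from the choice of $\lambda$.
\end{proof}

\section{The construction of $I$-complexes from the beginning of a resolution}

The resolution $F$ is itself an $I$-complex, but its first Betti numbers do not bound the later ones. In this section we replace $F$ by $I$-complexes for which they do. The second construction is a more economical version of the case $k=2$ of the first.

\begin{thm}
Let $0\neq I\subset\mf m$ be an ideal.
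\begin{enumerate}
\item Let $k\geq2$, $A(t)=\sum_{i=1}^{k-1}\beta_it^i$ and $B(t)=\sum_{i=k}^{2k-2}\beta_it^i$. There is an $I$-complex $C$ with $\rank C_1\leq\beta_1$ such that, coefficient by coefficient,
$$\sum_j(\rank C_j)\,t^j\ \leq\ \frac{1+A}{1-tA^3-(1+A)B}\,.$$
\item There is an $I$-complex $C$ with $\rank C_1\leq\beta_1$ such that
$$\rank C_j\ \leq\ \beta_1\cdot120^j\,(M/j)^{j/2}$$
whenever $1\leq j\leq\sqrt{\beta_1}$ and $M\geq\max(\beta_2,\beta_1^{3/2})$.
\end{enumerate}
\end{thm}

\begin{proof}
Any $I$-complex $U$ is the direct sum of a contractible complex and a minimal complex $C$, and $\rank C_j=\dim H_j(U\otimes\Bbbk)$. Since $\partial U_1\subset\mf m$, the contractible summand vanishes in degree $0$. Hence $C$ is again an $I$-complex. In each part it therefore suffices to construct an $I$-complex $U$ with $U_1=F_1$ and to bound the homology of $U\otimes\Bbbk$. Let $a=\beta_1$, let $x_1,\dots,x_a$ be a basis of $F_1$, and put $f_r=\partial x_r$.

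\medskip
(1) Let $L=F_1\oplus\dots\oplus F_{k-1}$ and $N=F_k\oplus\dots\oplus F_{2k-2}$. Write $F'=F_{\leq k-1}=R\oplus L$, and consider the subcomplex
$$D=R\otimes F'+F'\otimes R\ \subset\ F'\otimes F'.$$
The formulas $\mu(1\otimes x)=\mu(x\otimes1)=x$ define a chain map $D\to F$. The complement $L\otimes L$ of $D$ is free and lies in degrees at least $2$, and $F$ is exact in positive degrees. So $\mu$ extends to a chain map
$$\mu:F'\otimes F'\longrightarrow F_{\leq2k-2}=R\oplus L\oplus N .$$

Let $W$ be a copy of $L\otimes L$ with degrees raised by $1$, and write $[x|y]$ for the element corresponding to $x\otimes y$. Let $U$ be the tensor algebra of $L\oplus N\oplus W$ over $R$. Its differential is to be a derivation, given on $L\oplus N$ by the differential of $F$, where $F_0=R\cdot1$.

To define it on $W$, let $\pi:F'\otimes F'\to U$ be the multiplication of $U$. Let $\sigma:F'\otimes F'\to W$ vanish on $D$ and send $x\otimes y$ to $[x|y]$ for $x,y\in L$. Put
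$$\partial\sigma(v)=(\pi-\mu)(v)-\sigma(\partial v).$$
The right side vanishes on $D$, so this is well defined. Since $\pi-\mu$ is a chain map, $\partial^2\sigma(v)=0$. Thus $\partial^2$ is a derivation that vanishes on the generators, and so $\partial^2=0$. Sending the basis element of $K(f)$ with indices $r_1<\dots<r_j$ to the product $x_{r_1}\cdots x_{r_j}$ defines a chain map $K(f)\to U$. Hence $U$ is an $I$-complex.

Since $F$ is minimal, the differential of $U\otimes\Bbbk$ vanishes on $L$ and $N$, and sends $[x|y]$ to $xy-\mu(x\otimes y)$. From now on $L$, $N$, $W$ denote the corresponding $\Bbbk$-vector spaces. Filter $U\otimes\Bbbk$ by giving $L$ and $N$ weight $1$ and $W$ weight $2$. In the associated graded complex $\partial[x|y]=xy$. This complex is
$$\bigoplus_{r\geq0}\Omega\otimes(N\otimes\Omega)^{\otimes r},$$
where $\Omega$ is the tensor algebra of $L\oplus W$. Let $\omega(t)$ be the generating series of the homology of $\Omega$. Then the series of $H(U\otimes\Bbbk)$ is bounded coefficientwise by $\omega/(1-B\omega)$.

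To compute $\omega$, sort the words by their first letters:
$$\Omega=\Bbbk\oplus L\oplus LW\Omega\oplus(LL\Omega\oplus W\Omega).$$
The last summand is a subcomplex. It is the mapping cone of an isomorphism, hence exact. The quotient by it is the direct sum of the complexes $\Bbbk$, $L$ and $L\otimes W\otimes\Omega$. Therefore $\omega=1+A+tA^3\omega$, that is, $\omega=(1+A)/(1-tA^3)$. This proves (1).

\medskip
(2) Here we adjoin variables to $K(f)=\bigwedge F_1$ in the manner of Tate [15]. First adjoin a basis of $F_2$ as divided power variables of degree $2$, with the boundaries they have in $F$. For $r<r'$ choose $\zeta_{rr'}\in F_2$ with
$$\partial\zeta_{rr'}=f_rx_{r'}-f_{r'}x_r=\partial(x_rx_{r'}).$$
Then adjoin exterior variables $T_{rr'}$ of degree $3$ with $\partial T_{rr'}=x_rx_{r'}-\zeta_{rr'}$. The resulting complex $U$ contains $K(f)$ and is an $I$-complex.

Filter $U\otimes\Bbbk$ by giving the variables of degrees $1$ and $2$ weight $1$, and the $T_{rr'}$ weight $2$. The associated graded complex is $\Gamma\otimes\mathsf K$. Here $\Gamma$ is the divided power algebra of $F_2\otimes\Bbbk$, with zero differential. The factor $\mathsf K$ is the Koszul complex, over the exterior algebra $\Lambda=\bigwedge(F_1\otimes\Bbbk)$, on the central elements $x_rx_{r'}$.

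Let $\mathsf K_i$ be the part of $\mathsf K$ of degree $i$ in the $T_{rr'}$, and let $Z_i$, $B_i$, $H_i$ be its cycles, boundaries and homology. Grade these $\Lambda$-modules by the degree in the $x_r$ alone. Then $\mathsf K_i$ is free and generated in degree $0$, and the differential has degree $2$. We claim that
\begin{equation}
H_i\text{ vanishes in degrees greater than }i+1 .
\end{equation}

For a finitely generated graded $\Lambda$-module $V$ put
$$\reg V=\sup\{t-r:\Tor^\Lambda_r(\Bbbk,V)_t\neq0\}.$$
Since $\reg\Bbbk=0$, the number $\reg V$ is at most the top degree of $V$. We prove (8), together with $\reg Z_i\leq i$, by induction on $i$. We start from $Z_0=\Lambda$. Suppose that $\reg Z_i\leq i$. Then $H_i$ is generated in degrees at most $i$. It is annihilated by all $x_rx_{r'}$, so (8) holds for $i$, and $\reg H_i\leq i+1$. The exact sequences
$$0\to B_i\to Z_i\to H_i\to0,\qquad 0\to Z_{i+1}\to\mathsf K_{i+1}\to B_i(2)\to0$$
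now give $\reg B_i\leq i+2$, and then $\reg Z_{i+1}\leq i+1$. This proves the claim.

By (8),
$$\dim H_j(U\otimes\Bbbk)\ \leq\sum_{\substack{s+3i+2l=j\\ s\leq i+1}}\binom as\binom{\binom a2}{i}\binom{\beta_2+l-1}{l}.$$
We have $l\leq j\leq M$, and $x^r/r!\leq e^j(x/j)^r$ for all $x>0$ and $r\geq0$. So each term is at most
$$e^{3j}\,(a/j)^s\,(a^2/j)^i\,(2M/j)^l .$$
Put $g=(a^{3/2}/j)^{1/2}$. Then $(a/j)(a^2/j)=g^4$, and $j^2\leq a$ implies $1\leq g\leq a/j$. Since $s-i\leq1$,
$$(a/j)^s(a^2/j)^i=g^{s+3i}\Bigl(\frac{a}{jg}\Bigr)^{s-i}\leq a\,g^{s+3i}\leq a\,(M/j)^{(s+3i)/2}.$$
Each term is therefore at most $a\,(e^3\sqrt2)^j(M/j)^{j/2}$. There are at most $(j+1)^2\leq4^j$ terms, and $4e^3\sqrt2<120$. This proves (2).
\end{proof}

\section{On the Betti numbers of ideals of large height}

We now combine Theorem 2 with the corollary to Theorem 1. Betti numbers do not increase under localization. In proving Theorems 3 and 4 by contradiction we may therefore localize at a minimal prime of $I$ of height $d$. So we assume that $\dim R=d$ and that $I$ is $\mf m$-primary, and we put $n=d-1$.

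\begin{thm}
Let $k\geq2$, $0<\varepsilon\leq1$ and $\delta=\varepsilon^2/(128k^2)$. There is a number $d_0$, depending only on $k$ and $\varepsilon$, with the following property. If $I$ is an ideal of height $d\geq d_0$ in a Noetherian local ring, and
$$\beta_i\leq d^{\,i+\delta}\qquad\text{for }1\leq i<k,$$
then $\beta_j>d^{\,j-\varepsilon}$ for some $j$ with $k\leq j\leq2k-2$.
\end{thm}

\begin{proof}
Suppose that $\beta_j\leq d^{j-\varepsilon}$ for all these $j$. Put $\xi=\varepsilon/(8k)$, so that $\delta=\xi^2/2$ and $2\xi\leq1/8$. At the point $\tau=d^{2\xi-1}$ the polynomials of Theorem 2(1) satisfy
$$A(\tau)\leq k\,d^{\varepsilon/4},\qquad B(\tau)\leq k\,d^{-\varepsilon/2}.$$
Hence
$$\tau A(\tau)^3+(1+A(\tau))B(\tau)\ \leq\ k^3d^{-1/8}+2k^2d^{-\varepsilon/4},$$
which is at most $1/2$ for large $d$. The series in Theorem 2(1) has nonnegative coefficients. It therefore converges at $\tau$, with sum at most $4k\,d^{1/4}$. So there is an $I$-complex $C$ with $\rank C_1\leq\beta_1$ and $\rank C_j\leq4k\,d^{1/4}d^{(1-2\xi)j}$. For large $d$ this gives
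$$\rank C_{j+1}\ \leq\ n^{2+j(1-3\xi/2)}\qquad\text{for all }j\geq1 .$$

In the corollary to Theorem 1 take $\theta_0=\xi$ and
$$\rho(\theta)=\exp\Bigl(\frac{\xi-\theta}{1-\xi}\Bigr)\qquad(0\leq\theta\leq\xi).$$
On this interval $G=(1-\xi)\rho$. In particular,
$$G(0)=(1-\xi)\exp\Bigl(\frac{\xi}{1-\xi}\Bigr)>1+\frac{\xi^2}2=1+\delta .$$
Choose $\eta\in(0,\xi/2]$ with $G(0)-\eta>1+\delta$. The hypothesis of the corollary holds with $c=2$. For large $d$ it follows that $\beta_1\geq n^{G(0)-\eta}>d^{1+\delta}$, a contradiction.
\end{proof}

For $k=2$, the second part of Theorem 2 gives a sharper result.

\begin{thm}
Let $1\leq\alpha<16/15$ and
$$m<\gamma(\alpha):=2\alpha-2\sqrt{\alpha^2-\alpha}.$$
There is a number $d_0$, depending only on $\alpha$ and $m$, with the following property. If $I$ is an ideal of height $d\geq d_0$ in a Noetherian local ring, and $\beta_1\leq d^\alpha$, then $\beta_2>d^m$.
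\end{thm}

\begin{proof}
The condition $\alpha<16/15$ is equivalent to $3\alpha/2<\gamma(\alpha)$. After increasing $m$ we may thus assume that $m\geq3\alpha/2$. Suppose that $\beta_2\leq d^m$. Then Theorem 2(2) applies with $M=d^m$. Let $C$ be the $I$-complex it provides.

Choose $m'$ with $m<m'<\gamma(\alpha)$. Then $3/2<m'<2$. Put
$$\theta_0=2-m'<\tfrac12,\qquad \rho(\theta)=\frac{m'-\theta}{2m'-2}\qquad(0\leq\theta\leq\theta_0).$$
We have $\rho(\theta_0)=1$, and on $[0,\theta_0]$
$$G(\theta)=\frac{(m'-\theta)^2}{4m'-4},\qquad\frac{G(\theta)}{\rho(\theta)}=\frac{m'-\theta}2 .$$
The number $\gamma(\alpha)$ is the smaller root of $X^2-4\alpha X+4\alpha$. Since $m'<\gamma(\alpha)$, we get $G(0)>\alpha$. Choose $\eta>0$ with $\eta<(m'-m)/2$ and $G(0)-\eta>\alpha$.

Let $d$ be large and $1\leq j<n^{\theta_0}$. By Krull's theorem $\beta_1\geq d$, so $j+1\leq\sqrt{\beta_1}$. Theorem 2(2) gives
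$$\rank C_{j+1}\ \leq\ 120\,d^{\alpha+1}\bigl(120\,d^{m/2}j^{-1/2}\bigr)^j\ \leq\ n^{3+j((m'-\theta_j)/2-\eta)} .$$
The corollary to Theorem 1 now yields $\beta_1\geq n^{G(0)-\eta}>d^\alpha$, a contradiction.
\end{proof}

\begin{remark}
\begin{enumerate}
\item As $\alpha$ increases from $1$ to $16/15$, the exponent $\gamma(\alpha)$ decreases from $2$ to $8/5$. So every ideal of height $d$ has at least $d^{16/15-o(1)}$ generators or at least $d^{8/5-o(1)}$ relations.
\item In Theorem 2(2), exactness of $F$ was used only to choose the $\zeta_{rr'}$. The bound of Theorem 4 therefore applies to any set of relations, among minimal generators of an $\mf m$-primary ideal, whose span contains the Koszul relations.
\item The restriction $\alpha<16/15$ comes from the term $\beta_1^{3/2}$ in Theorem 2(2). This term accounts for the elements $x_rT_{r'r''}$, whose boundaries record the failure of associativity of the products $\zeta_{rr'}$. We have no reason to think that $16/15$ is optimal; the conjecture predicts the exponent $2$ for all ideals of finite projective dimension.
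\end{enumerate}
\end{remark}

We end with the precise form of statements (A) and (B). The bound for $\beta_3$ comes from a bound for the rank of the third syzygy module of $R/I$. The syzygy theorem gives $3$ for this rank, the value attained by the ideals of Bruns, while Horrocks predicts $\binom{d-1}{2}$.

\begin{cor}
Let $0<\varepsilon\leq1/2$, and let $d$ be sufficiently large in terms of $\varepsilon$. For every ideal $I$ of height $d$ in a Noetherian local ring:
\begin{enumerate}
\item $\beta_2>d^{16/15-\varepsilon}$;
\item if $I$ is generated by at most $d^{1+\varepsilon^2/16}$ elements, then $\beta_2$, $\beta_3$ and the rank of the third syzygy module of $R/I$ all exceed $d^{2-\varepsilon}$.
\end{enumerate}
\end{cor}

\begin{proof}
At a minimal prime of $R$ the complex $F$ is split exact. There the second and third syzygy modules of $R/I$ are free of ranks $\beta_1-1$ and $\beta_2-\beta_1+1$; this is the rank meant in (2). In particular, $\beta_2\geq\beta_1-1$ and $\beta_3\geq\beta_2-\beta_1+1$.

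For (1), choose $\alpha\geq1$ with $16/15-\varepsilon<\alpha<16/15$. If $\beta_1>d^\alpha$, then $\beta_2>d^\alpha-1$. Otherwise Theorem 4 gives $\beta_2>d^{3/2}$.

For (2), put $\alpha=1+\varepsilon^2/16$. Then $\alpha\leq65/64$, and
$$\gamma(\alpha)\geq2-2\sqrt{\alpha-1}=2-\varepsilon/2 .$$
Theorem 4 gives $\beta_2>d^{2-3\varepsilon/4}$. Hence $\beta_2-\beta_1+1>d^{2-\varepsilon}$ for large $d$.
\end{proof}

\end{document}
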